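\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\jJ}{\mathcal{J}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}

\title{Effective boundedness of $K3$ fibered Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Calabi--Yau threefolds fibered by $K3$ or abelian surfaces, with arbitrary singular fibers. We give an explicit bound for the discriminant of the lattice which polarizes the fibers. If the very general fiber has Picard number one, then its degree is less than $2.5\cdot 10^{8}$ in the $K3$ case and less than $1600$ in the abelian case. We deduce that every $K3$ fibered Calabi--Yau threefold is birational to a hypersurface of degree less than $10^{56}$ in $\PP^4$. The proof combines the positivity of Noether--Lefschetz numbers with Poisson summation.
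\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
A basic problem on Calabi--Yau threefolds is to decide whether they form finitely many families, and to bound their numerical invariants. Most is known when there is a fibration. For elliptic fibrations over rational surfaces, birational boundedness was proved by Gross~\cite{Gro}, and boundedness by Filipazzi--Hacon--Svaldi~\cite{FHS}. Explicit bounds in the elliptic case are surveyed in~\cite{Lee}.

When the base is a curve, the general fiber is a $K3$ or an abelian surface, and there is a new difficulty. Polarized surfaces of these types lie in infinitely many moduli spaces, one for each degree, and one must show that only finitely many degrees are needed. This was overcome by Engel--Filipazzi--Greer--Mauri--Svaldi~\cite{EFGMS}, who proved that fibered Calabi--Yau threefolds are bounded. Their theorem does not supply a numerical bound. Explicit results are available when the fibers are prescribed. Doran--Harder--Novoseltsev--Thompson~\cite{DHNT} classified fibrations polarized by a series of lattices of rank $19$. Mboya~\cite{Mbo} studied quartic fibrations in scrolls, and pointed out that general boundedness leaves such effective questions open. To our knowledge no explicit bound for the degree of the fibers was known, even when the very general fiber has Picard number one and all the singular fibers are nodal.

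In this article we obtain explicit bounds, with no assumption on the Picard number or on the singular fibers. The proofs do not use~\cite{EFGMS}.

\subsection{Main result I: fibers of Picard number one}
Let $X$ be a \textit{Calabi--Yau threefold}, by which we mean a smooth complex projective threefold with $K_X\sim 0$ and $H^1(X,\oO_X)=0$. Let
\begin{align}\label{fib}
\pi\colon X\to \PP^1
\end{align}
be a surjective morphism with connected fibers. A smooth fiber $F$ is a $K3$ surface or an abelian surface.

\begin{theorem}\label{thm:I}\emph{(Theorem~\ref{thm:rankone})}
Suppose that the N\'eron--Severi group of the very general fiber of \eqref{fib} is generated by a class of square $2d$. Then
\begin{align*}
2d<2.5\cdot 10^{8}\ \text{ if $F$ is a $K3$ surface},\qquad
2d<1600\ \text{ if $F$ is abelian}.
\end{align*}
\end{theorem}

\subsection{Main result II: arbitrary fibers}
In general the role of the degree is played by the lattice $M\subset H^2(F,\Z)$ of monodromy invariant classes. It is the saturation of the image of $\mathrm{Pic}(X)$, and it may be smaller than the N\'eron--Severi lattice of the very general fiber.

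\begin{theorem}\label{thm:II}\emph{(Theorem~\ref{thm:lattice})}
For any fibration \eqref{fib}, let $\rho$ be the rank of $M$. Then
\begin{align*}
|\det M|<400\cdot 16^{\,b_2(F)-2-\rho}.
\end{align*}
\end{theorem}

\subsection{Main result III: projective models}
For $K3$ fibrations, Theorem~\ref{thm:II} leads to an effective form of birational boundedness.

\begin{theorem}\label{thm:III}\emph{(Theorem~\ref{thm:model})}
Every $K3$ fibered Calabi--Yau threefold is birational to a hypersurface in $\PP^4$ of degree less than $10^{56}$. If the very general fiber has Picard number one, the degree can be taken less than $2\cdot 10^{21}$.
\end{theorem}

We do not expect any of these constants to be optimal. We do not prove an analogue of Theorem~\ref{thm:III} for abelian fibrations, where a class in $M$ need not be the restriction of a divisor on $X$.

\subsection{Summary}
For a nodal $K3$ fibration of degree $2d$, the Noether--Lefschetz numbers are the coefficients of a vector valued modular form of weight $21/2$, by Kudla--Millson~\cite{KM}, Borcherds~\cite{Bor} and Maulik--Pandharipande~\cite{MP}. In the situation of Theorem~\ref{thm:I} its constant term is $-2$, its other coefficients are non-negative, and one of them is the number $\nu$ of nodes. Comparing its values at $iy$ and $i/y$ gives
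\begin{align*}
\nu\, e^{-2\pi y}\le 2\bigl(1+y^{-21/2}(2d)^{-1/2}\bigr)\qquad (y>0).
\end{align*}
The topology of $X$ forces $\nu\ge 44$, so $d$ is bounded. This use of positivity is in the spirit of the Cohn--Elkies bound for sphere packings~\cite{CE}.

Worse singular fibers add boundary terms to the modular form; see~\cite{Gar},~\cite{EGT}. We only need an inequality, and in Section~\ref{sec:NL} we prove it directly by summing Kudla's Green functions~\cite{Kud} over a lattice and its dual. In Section~\ref{sec:local} we bound the contribution of an arbitrary singular fiber from below in terms of the rank of $\gamma-1$, where $\gamma$ is its monodromy. This is the main step, and it needs no classification of singular fibers. Theorems~\ref{thm:I} and~\ref{thm:II} are deduced in Section~\ref{sec:bounds}, and Theorem~\ref{thm:III} in Section~\ref{sec:models}.

\subsection{Notation and convention}
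A lattice is a free abelian group of finite rank with a non-degenerate $\Q$-valued symmetric form $(\ ,\ )$. On a negative definite space we write $|v|^2=-(v,v)$. For a Euclidean lattice $\Gamma$ of rank $k$ we put $\theta_\Gamma(y)=\sum_{v\in\Gamma}e^{-\pi y|v|^2}$. Poisson summation gives
\begin{align}\label{gauss}
\theta_\Gamma(y)\ge \frac{y^{-k/2}}{\covol(\Gamma)},\qquad
\theta_\Gamma(y/2)\le 2^{k/2}\theta_\Gamma(y).
\end{align}
We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $dd^c\log|t|^2$ is the unit mass at $0$.

\section{A Noether--Lefschetz inequality}\label{sec:NL}
\subsection{Lattices attached to a fibration}
Let $\Sigma\subset\PP^1$ be the set of critical values of \eqref{fib}, and $U$ its complement. The lattice $\Lambda=H^2(F,\Z)$ is even and unimodular. By the global invariant cycle theorem~\cite{Del1}, $M_\Q$ is the image of $H^2(X,\Q)$. Since $H^2(X,\oO_X)=0$, the lattice $M$ consists of divisor classes and has signature $(1,\rho-1)$. Therefore
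\begin{align*}
L_0=M^{\perp}\subset\Lambda
\end{align*}
has signature $(2,b_2(F)-\rho-2)$, and $|\det L_0|=|\det M|$.

Fix a nowhere vanishing holomorphic $3$-form $\Omega$ on $X$. A local coordinate $t$ on $\PP^1$ gives a local generator $\sigma=\Omega/dt$ of
\begin{align}\label{hodge}
\pi_*\omega_{X/\PP^1}\cong\oO_{\PP^1}(2).
\end{align}
We denote its period vector by $\omega$. This is a multivalued holomorphic function with values in $L_0\otimes\CC$, and
\begin{align*}
\|\sigma\|^2:=\int_{X_t}\sigma\wedge\bar\sigma=(\omega,\bar\omega).
\end{align*}
Let $A_0\subset L_0\otimes\Q$ be the space of vectors $v$ for which $(v,\omega)$ vanishes identically. It is negative definite and monodromy invariant. It is zero if the very general fiber has Picard number one. To deal with the case $A_0\neq0$ we make the following definition.

\begin{defi}\label{def:red}
Let $A_1\subset A_0$ be a monodromy invariant subspace, and $V$ its orthogonal complement in $L_0\otimes\Q$. The image $L$ of $L_0$ under the orthogonal projection to $V$ is called a reduction of $L_0$.
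\end{defi}

In Sections~\ref{sec:NL} and~\ref{sec:local} we fix a reduction $L$, and write
\begin{align*}
n=\dim V,\qquad \Delta=|\det L|,\qquad A=A_0\cap V.
\end{align*}
The vector $\omega$ lies in $V_\CC$, so $L$ underlies a polarized variation of Hodge structure on $U$ with Hodge numbers $(1,n-2,1)$. We have $2\le n\le21$. For $b\in\Sigma$, let $\gamma_b$ be the local monodromy and put
\begin{align*}
r_b=\dim(\gamma_b-1)V.
\end{align*}

\begin{lem}\label{lem:basic}
(i) The space $V$ has no non-zero invariant vector, and we have $(\gamma-1)L^\vee\subset L$ for every element $\gamma$ of the monodromy group.

(ii) We have $\sum_{b\in\Sigma}r_b\ge 2n+2$.
\end{lem}
\begin{proof}
(i) The first claim holds since $V\cap M_\Q=0$. As $\Lambda$ is unimodular, $L_0^\vee$ is the orthogonal projection of $\Lambda$. Hence $(\gamma-1)L_0^\vee=(\gamma-1)\Lambda\subset L_0$. Since $L^\vee=L_0^\vee\cap V$, we obtain $(\gamma-1)L^\vee\subset L_0\cap V\subset L$.

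(ii) Let $j\colon U\hookrightarrow\PP^1$. By (i), the sheaf $j_*V$ has no $H^0$ or $H^2$, so
\begin{align*}
\dim H^1(\PP^1,j_*V)=\sum_b r_b-2n.
\end{align*}
By Zucker~\cite{Zuc}, $H^1(\PP^1,j_*V_\CC)$ is the $L^2$-cohomology of $V_\CC$. The $1$-form $\omega\,dt$ is globally defined, closed and square integrable. Its pairing with itself is zero, and its pairing with its conjugate is $\pm\int_X\Omega\wedge\bar\Omega\neq0$. So it and its conjugate give two independent classes.
\end{proof}

\subsection{Green functions}
A point $z=[\omega]$ of the period domain of $L$ determines the positive plane spanned by $\Ree\omega$ and $\Imm\omega$. The projection of $v\in V_\R$ to this plane has square
\begin{align*}
R(v)=\frac{2|(v,\omega)|^2}{(\omega,\bar\omega)}.
\end{align*}
For $s>0$ we have the Euclidean norm
\begin{align*}
\|v\|_s^2=(1+s)R(v)-(v,v).
\end{align*}
The Hodge norm is $\|v\|=\|v\|_1$. For this norm, the pairing identifies $V_\R$ isometrically with its dual, and $\covol(L)=\Delta^{1/2}$.

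Let $E(x)=\int_1^\infty e^{-xs}ds/s$. The function $E(x)+\log x$ is smooth at $0$, and $0<E(x)\le e^{-x}\log(1+1/x)$. For $y>0$, Kudla's Green function~\cite{Kud} is
\begin{align}\label{xi}
\xi_y(v)=e^{\pi y(v,v)}E(2\pi yR(v))=\int_1^\infty e^{-\pi y\|v\|_s^2}\frac{ds}{1+s}.
\end{align}
We regard it as a function on the universal cover of $U$. We put
\begin{align*}
c=-dd^c\log\|\sigma\|^2,\qquad \varepsilon=y^{-n/2}\Delta^{-1/2}.
\end{align*}
The following properties of the Kudla--Millson form are known~\cite{KM},~\cite{Kud}. We include the proof because the signs matter.

\begin{lem}\label{lem:KM}
There are smooth $(1,1)$-forms $\varphi_y(v)$, rapidly decreasing in $v$ locally uniformly on the universal cover, with the following properties.

(i) If $v\in V\setminus A$, then $dd^c\xi_y(v)\le\varphi_y(v)$ as currents.

(ii) If $v\in A$, then $\varphi_y(v)=-e^{-\pi y|v|^2}c$.

(iii) We have $\sum_{v\in L}\varphi_y(v)+\varepsilon\sum_{v\in L^\vee}\varphi_{1/y}(v)=0$.
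\end{lem}
\begin{proof}
At a given point, rescale $\omega$ by a holomorphic function so that $(\omega,\bar\omega)=1$ and $(\omega',\bar\omega)=0$ there. Then $w=\omega'$ is orthogonal to the positive plane. With $|w|^2=-(w,\bar w)$ and $\kappa=\frac{i}{2\pi}dt\wedge d\bar t$, we have $c=|w|^2\kappa$. Define
\begin{align*}
\varphi_y(v)=\bigl(4\pi y|(v,w)|^2-|w|^2\bigr)e^{-\pi y\|v\|^2}\kappa.
\end{align*}
Then (ii) is clear.

Put $x=2\pi yR(v)$. The first two derivatives of $E(x)$ with respect to $\log x$ are $-e^{-x}$ and $xe^{-x}$. Where $(v,\omega)\ne0$, we have $dd^c\log x=c$ and $\partial\log x=(v,w)(v,\omega)^{-1}dt$. Hence $dd^c\xi_y(v)=\varphi_y(v)$ there. By the Poincar\'e--Lelong formula, $\varphi_y(v)-dd^c\xi_y(v)$ is $e^{\pi y(v,v)}$ times the divisor of $(v,\omega)$. This proves (i).

In one real variable $x$, the Fourier transform of $(4\pi yx^2-1)e^{-\pi yx^2}$ is $-y^{-1/2}(4\pi x^2/y-1)e^{-\pi x^2/y}$. Applying this in the directions of $\Ree w$ and $\Imm w$, we see that the Fourier transform of $\varphi_y$ is $-y^{-n/2}\varphi_{1/y}$. Thus (iii) is the Poisson summation formula.
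\end{proof}

\subsection{The global inequality}
If the period map is not constant, we define
\begin{align}\label{def:u}
u=\sum_{v\in L\setminus A}\xi_y(v)+\varepsilon\sum_{v\in L^\vee\setminus A}\xi_{1/y}(v).
\end{align}
This is monodromy invariant, so it is a function $U\to[0,\infty]$. If the period map is constant, we set $u=0$. In both cases we put
\begin{align*}
C=\theta_{L\cap A}(y)+\varepsilon\,\theta_{L^\vee\cap A}(1/y).
\end{align*}
The poles of the terms in \eqref{def:u} may be dense, so convergence needs a proof.

\begin{lem}\label{lem:conv}
The function $u$ is locally integrable on $U$, and $dd^cu\le Cc$.
\end{lem}
\begin{proof}
If the period map is constant, then $c=0$ and there is nothing to prove. Otherwise let $W\subset V_\R$ be the space of real vectors $v$ with $(v,\omega)\equiv0$. Then $W\cap V=A$. We claim that $W_\CC$ is defined over $\overline{\Q}$.

By~\cite[Proposition~1.13]{Del2}, the variation $V_\CC$ is a sum $\bigoplus V_i\otimes W_i$. Here the $V_i$ are complex variations whose local systems are irreducible and pairwise non-isomorphic, and the $W_i$ are constant. Moreover the Hodge decomposition of $V_i$ is determined by its local system up to a shift. If $V_i$ is unitary, the Hodge decomposition of $V_i\otimes W_i$ is therefore flat. The line $H^{2,0}$ and its conjugate are not flat, so this summand has type $(1,1)$ and lies in $W_\CC$. Conversely $W$ is negative definite and invariant, so its constituents are unitary. Hence $W_\CC$ is a sum of isotypic components of a rational representation, which proves the claim.

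Let $K$ be a small closed disc in the universal cover. The function $v\mapsto\max_K|(v,\omega)|$ is a norm on $V_\R/W$. By the claim and Liouville's inequality, on $(L\cup L^\vee)\setminus A$ it is bounded below by a constant times a fixed negative power of $\|v\|$. Also $\int_K\bigl|\log|f|\bigr|$ is bounded on the unit sphere of a finite dimensional space of holomorphic functions $f$. It follows that
\begin{align*}
\int_K|\log R(v)|=O\bigl(\log(2+\|v\|)\bigr).
\end{align*}
Since $\xi_y(v)\le e^{-\pi y\|v\|^2}\log(1+1/(2\pi yR(v)))$, the series \eqref{def:u} converges in $L^1(K)$. The inequality now follows by summing Lemma~\ref{lem:KM}~(i) and using (ii) and (iii).
\end{proof}

Let $t$ be a coordinate centered at $b\in\Sigma$. At a general point of a component of $X_b$ of multiplicity $m$, we can write $t=x_1^m$ in local coordinates. Integrating near this point gives
\begin{align}\label{lower}
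\|\sigma\|^2\ge \mathrm{const}\cdot|t|^{-2+2/m}.
\end{align}
In particular $\|\sigma\|$ is bounded away from zero.

\begin{defi}
The weight of the fiber $X_b$ is
\begin{align*}
w_b=\liminf_{t\to0}\frac{u+C\log\|\sigma\|^2}{-\log|t|^2}\ \ge 0.
\end{align*}
\end{defi}

\begin{prop}\label{prop:global}
For every $y>0$ we have $\sum_{b\in\Sigma}w_b\le 2C$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:conv}, the function $\psi=-u-C\log\|\sigma\|^2$ agrees almost everywhere with a subharmonic function away from $\Sigma$. It is bounded above near each $b\in\Sigma$, since $u\ge0$ and \eqref{lower} holds. So it extends subharmonically across $b$, and the mass of $dd^c\psi$ at $b$ is at least $w_b$. The positive measures $dd^c\psi$ do not depend on the coordinate $t$, and they glue to a measure on $\PP^1$. By \eqref{hodge}, its total mass is $2C$.
\end{proof}

\section{Weights of singular fibers}\label{sec:local}
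\subsection{Local monodromy}
Fix $b\in\Sigma$, and write $\gamma=\gamma_b$ and $r=r_b$. We put $t=e^{2\pi i\tau}$ and $\eta=\Imm\tau$, so that $-\log|t|^2=4\pi\eta$. All estimates are for $\eta\to\infty$ and $0\le\Ree\tau\le1$.

We have $\omega(\tau+1)=\gamma\omega(\tau)$. On $V$ we can write $\gamma=\gamma_se^N$, where $\gamma_s$ has finite order and commutes with the nilpotent operator $N$. By the regularity of periods, $e^{-\tau N}\omega$ is meromorphic in a root of $t$. Let
\begin{align*}
t^{-\alpha}f,\qquad \alpha\in\Q,\quad 0\neq f\in V_\CC
\end{align*}
be its leading term. Then $\gamma_sf=e^{-2\pi i\alpha}f$. Schmid's nilpotent orbit theorem~\cite{Sch} says that $[e^{\tau N}f]$ lies in the period domain for $\eta\gg0$, and that its invariant distance from $[\omega(\tau)]$ tends to zero. In particular the polynomial
\begin{align*}
P(\eta)=(e^{\tau N}f,\overline{e^{\tau N}f})=(e^{2i\eta N}f,\bar f)
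\end{align*}
is positive for $\eta\gg0$, and we have
\begin{align}\label{asym}
\|\sigma\|^2=|t|^{-2\alpha}\bigl(P(\eta)+o(1)\bigr).
\end{align}
By \eqref{lower} we have $\alpha\ge0$. Since $\Omega$ is square integrable, $\alpha<1$. We treat separately the three cases
\begin{align*}
\alpha=0,\ N=0;\qquad \alpha>0;\qquad \alpha=0,\ N\neq0.
\end{align*}

In the first two cases we bound $u$ from below by those terms of \eqref{def:u} for which $R(v)\to0$. If the period map is constant, there are no such terms, so these bounds also hold for $u=0$. The monodromy is then finite, and the third case does not occur.

We will use the following lemma.

\begin{lem}\label{lem:covol}
Let $S=L\cap(\gamma-1)V$. For the Hodge norm at any point of the period domain, we have
\begin{align*}
\covol(S)^2\le\|\wedge^r(\gamma-1)\|,\qquad
\covol(L^\vee\cap V^\gamma)=\Delta^{-1/2}\covol(S).
\end{align*}
\end{lem}
\begin{proof}
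The sublattice $S$ is primitive and $S^\perp=V^\gamma$. So $L^\vee/(L^\vee\cap V^\gamma)$, with the quotient norm, is the Euclidean dual of $S$. Its covolume is $1/\covol(S)$, which gives the equality. By Lemma~\ref{lem:basic}~(i), $\gamma-1$ maps this quotient injectively into $S$. It multiplies volumes by $\|\wedge^r(\gamma-1)\|$, which gives the inequality.
\end{proof}

\subsection{Fibers with rational double points}
\begin{prop}\label{prop:ADE}
Suppose that $\alpha=0$ and $N=0$. Then $w_b\ge re^{-2\pi y}$. If $F$ is abelian, then $r=0$.
\end{prop}
\begin{proof}
By \eqref{asym}, $\|\sigma\|$ is bounded, so $X_b$ is reduced by \eqref{lower}. The restriction of $\sigma$ generates the dualizing sheaf of $X_b$. By Fatou's lemma it is square integrable on the smooth locus, so it extends holomorphically to a resolution. Therefore the conductor of $X_b$ is trivial and its singularities are canonical. In other words, $X_b$ has only rational double points.

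If $F$ is abelian, the minimal resolution of $X_b$ has trivial canonical bundle and $\chi(\oO)=0$. It is an abelian surface and has no rational curves. Hence $X_b$ is smooth and $r=0$. From now on let $F$ be a $K3$ surface.

At a singular point $x\in X_b$, the vanishing cycles form an irreducible $ADE$ root system $\Phi_x\subset L_0$. Let $h_x$ be its Coxeter number. In suitable local coordinates, $t$ is a weighted homogeneous polynomial of degree $1$, with weights adding up to $1+1/h_x$. Scaling a vanishing cycle gives
\begin{align}\label{period}
(\delta,\omega)=O(|t|^{1/h_x}),\qquad \delta\in\Phi_x.
\end{align}
The systems $\Phi_x$ are mutually orthogonal, and $\gamma$ acts on $\Lambda$ as a product of Coxeter elements, one for each $x$. So they span
\begin{align*}
(\gamma-1)\Lambda_\Q=(\gamma-1)V\oplus(\gamma-1)A_1.
\end{align*}
Thus the image $\bar\delta\in L$ of a root $\delta$ is its orthogonal projection to the $r$-dimensional subspace $(\gamma-1)V$ of this span. We have $\sum_{\delta\in\Phi_x}(\delta,v)^2=2h_x|v|^2$ for $v$ in the span of $\Phi_x$. Taking the trace of the projection, we get
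\begin{align}\label{trace}
\sum_x\frac1{h_x}\sum_{\delta\in\Phi_x}|\bar\delta|^2=2r.
\end{align}

The lattice $L_0\cap A_0$ consists of divisor classes on $F$ orthogonal to an ample class. By Riemann--Roch it has no vector of square $-2$. It follows that $\bar\delta\notin A$. It also follows that two distinct roots with the same image satisfy $|\delta-\delta'|^2\ge4$, so the angle between them is not acute. If exactly $j$ roots have image $p$, their sum has squared length at most $2j$ and projects to $jp$. Hence
\begin{align*}
j|p|^2\le2.
\end{align*}
Let $h(p)$ be the least Coxeter number attached to these $j$ roots. Together they contribute at most $2/h(p)$ to \eqref{trace}. Therefore $\sum_p1/h(p)\ge r$, where $p$ runs over the distinct images. By \eqref{period} and $|p|^2\le2$, we have
\begin{align*}
\xi_y(p)\ge\frac{e^{-2\pi y}}{h(p)}\bigl(-\log|t|^2\bigr)-O(1).
\end{align*}
Summing over $p$ gives the result.
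\end{proof}

\subsection{Fibers with positive exponent}
\begin{prop}\label{prop:alpha}
Suppose that $\alpha>0$. Then $w_b\ge\frac13(2y)^{-r/2}$.
\end{prop}
\begin{proof}
The nilpotent orbit is orthogonal to $V^{\gamma_s}$. So $V^{\gamma_s}$ is negative definite, $N$ vanishes on it, and it equals $V^\gamma$.

For $v\in V^\gamma$, the function $(v,\omega)=(v,e^{-\tau N}\omega)$ is single valued and holomorphic in $t\neq0$. It is $O(|t|^{-\alpha})$ with $\alpha<1$, hence bounded. By \eqref{asym} we get $R(v)=O(|t|^{2\alpha})$. Thus each $v\in L^\vee\cap V^\gamma$ contributes at least $\alpha\varepsilon e^{-\pi|v|^2/y}$ to $w_b$. It does so through $u$ if $v\notin A$, and through $C\log\|\sigma\|^2$ if $v\in A$.

We apply Lemma~\ref{lem:covol} at a point of the nilpotent orbit. There the decomposition $V=V^\gamma\oplus S_\Q$ is orthogonal for the Hodge norm. Using \eqref{gauss}, we obtain
\begin{align*}
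w_b\ge\alpha\varepsilon\,\theta_{L^\vee\cap V^\gamma}(1/y)
\ge\frac{\alpha\, y^{-r/2}}{\covol(S)}
\ge\frac{\alpha\, y^{-r/2}}{|\det(\gamma-1\mid S_\Q)|^{1/2}}.
\end{align*}

Let $m\ge2$ be the order of $e^{2\pi i\alpha}$, so that $\alpha\ge1/m$. Let $k$ be the degree of the $m$-th cyclotomic polynomial, and $l$ its value at $1$. Thus $l=p$ if $m$ is a power of a prime $p$, and $l=1$ otherwise. This polynomial divides the characteristic polynomial of $\gamma$ on $S_\Q$, whose roots have modulus one. So the determinant above is at most $2^{r-k}l$, and it remains to check
\begin{align*}
m^2l\le 9\cdot2^k.
\end{align*}
For $k=1,2,4,6,8$, the largest values of $m^2l$ are $8,36,144,343,900$. For $10\le k\le20$ we have $m\le66$, and the largest value is $19^3<9\cdot2^{10}$. As $k\le21$, this covers all cases.
\end{proof}

\subsection{Fibers with infinite monodromy}
\begin{prop}\label{prop:cusp}
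Suppose that $\alpha=0$ and $N\neq0$. Then $w_b\ge\frac1\pi(2y)^{-r/2}$.
\end{prop}
\begin{proof}
Put $\Theta(s)=\sum_{v\in L}e^{-\pi y\|v\|_s^2}$. Poisson summation gives
\begin{align*}
\varepsilon\sum_{v\in L^\vee}e^{-\pi\|v\|_s^2/y}=s^{-1}\Theta(1/s).
\end{align*}
Fix $T>1$ and cut off the integrals \eqref{xi} at $s=T$. The omitted vectors of $A$ then account for a constant only. Substituting $s\mapsto1/s$ in the sum over $L^\vee$, and using \eqref{gauss}, we get
\begin{align}\label{ulow}
u+O(1)\ge\int_{1/T}^T\frac{\Theta(s)\,ds}{1+s}
\ge y^{-r/2}\int_{1/T}^T\frac{ds}{(1+s)\covol_s(S)}.
\end{align}
Here $\covol_s$ refers to $\|\cdot\|_s$. The ratio of these norms at $[\omega(\tau)]$ and at $[e^{\tau N}f]$ tends to $1$, uniformly for $s\in[1/T,T]$. So we may estimate $\covol_s(S)$ along the nilpotent orbit.

The nilpotent orbit now lies in $V^{\gamma_s}\otimes\CC$. Hence $V'=(V^{\gamma_s})^\perp$ is negative definite and $N$ vanishes on it. Since $h^{2,0}=1$, the limit mixed Hodge structure~\cite{Sch} shows that $N$ has rank two: its non-trivial Jordan blocks have sizes $2,2$ or size $3$. A nilpotent skew operator of rank two has the form
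\begin{align*}
N(x)=(x,v_1)v_2-(x,v_2)v_1,\qquad (v_1,v_1)=(v_1,v_2)=0.
\end{align*}
Thus $S_\Q=V'\oplus\langle v_1,v_2\rangle$ and $\dim V'=r-2$. The spaces $V'$ and $V^{\gamma_s}$ are orthogonal for all the norms $\|\cdot\|_s$, and on $V'$ these norms do not depend on $s$. We have $\wedge^2(e^N-1)=\wedge^2N$, which has norm $\|v_1\wedge v_2\|_1^2$. Therefore
\begin{align*}
\|\wedge^r(\gamma-1)\|\le2^{r-2}\|v_1\wedge v_2\|_1^2.
\end{align*}
The ratio $\covol_s(S)/\|v_1\wedge v_2\|_s$ is independent of $s$, so Lemma~\ref{lem:covol} gives
\begin{align}\label{covs}
\covol_s(S)\le2^{r/2-1}\|v_1\wedge v_2\|_s.
\end{align}

Put $f_i=(f,v_i)$ and $\beta=(v_2,v_2)$. The periods of $v_1$ and $v_2$ along the nilpotent orbit are $f_1$ and $f_2+\tau\beta f_1$, and
\begin{align*}
P(\eta)=(f,\bar f)-4\eta\Imm(f_1\bar f_2)+2\eta^2\beta|f_1|^2.
\end{align*}
So the quadratic form $R$ has Gram determinant $(P'/2P)^2$ in the basis $v_1,v_2$, and $\beta R(v_1)=P''/2P$. It follows that
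\begin{align*}
\|v_1\wedge v_2\|_s^2=(1+s)^2\Bigl(\frac{P'}{2P}\Bigr)^2-(1+s)\frac{P''}{2P}.
\end{align*}
This is positive, so $P$ has degree one or two. Accordingly $\eta\|v_1\wedge v_2\|_s$ tends to
\begin{align*}
g(s)=\frac{1+s}2\qquad\text{or}\qquad g(s)=\sqrt{s(1+s)}.
\end{align*}
In both cases $\int_0^\infty ds/((1+s)g(s))=2$. We insert \eqref{covs} into \eqref{ulow}, and let first $\eta$ and then $T$ tend to infinity. This gives $\liminf u/\eta\ge4(2y)^{-r/2}$. Since $-\log|t|^2=4\pi\eta$, the result follows.
\end{proof}

\begin{exam}
Let $X$ be the fiber product of two general rational elliptic surfaces. For $L=L_0$ we have $n=4$, $\Delta=1$ and $A=0$. There are $24$ singular fibers, each with $\alpha=0$, $N\neq0$ and $r=2$. At $y=1$, Propositions~\ref{prop:global} and~\ref{prop:cusp} give $12/\pi\le4$. So the constant $1/\pi$ in Proposition~\ref{prop:cusp} cannot be replaced by any number larger than $1/3$.
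\end{exam}

\section{Bounds for the polarizing lattice}\label{sec:bounds}
\subsection{Choice of the parameter}
For $2\le n\le21$ we define
\begin{align*}
y_n=\frac1{2\pi}\log\frac{7(n+1)}{11}.
\end{align*}
These numbers increase with $n$ and lie between $1/10$ and $1/2$.

\begin{prop}\label{prop:main}
For every reduction $L$ of rank $n$, and for $y=y_n$, we have
\begin{align*}
\frac{11}7\le\theta_{L\cap A}(y)+y^{-n/2}\Delta^{-1/2}\,\theta_{L^\vee\cap A}(1/y).
\end{align*}
\end{prop}
\begin{proof}
Consider $G(y)=e^{2\pi y}\log\frac1{2y}$. We have $G(y_n)>3$ for $n=2,3,4$, and $G(y_{21})>2.43$. The function $G$ is log-concave on $[1/(2e),1/2)$, and this interval contains $y_4$. Hence $G(y_n)>2.43>2\pi/e$ for all $n$. Using $e^x\ge ex$, we obtain for $y=y_n$ and $r\ge0$
\begin{align*}
\frac1\pi(2y)^{-r/2}\ge\frac{er}{2\pi}\log\frac1{2y}\ge re^{-2\pi y}.
\end{align*}
So Propositions~\ref{prop:ADE}, \ref{prop:alpha} and~\ref{prop:cusp} give $w_b\ge r_be^{-2\pi y}$ for every $b\in\Sigma$. By Lemma~\ref{lem:basic}~(ii) and Proposition~\ref{prop:global}, we conclude that $C\ge(n+1)e^{-2\pi y}=11/7$.
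\end{proof}

\subsection{Picard number one}
\begin{thm}\label{thm:rankone}
Suppose that the N\'eron--Severi group of the very general fiber is generated by a class of square $2d$. Then $2d<2.5\cdot10^8$ if $F$ is a $K3$ surface, and $2d<1600$ if $F$ is abelian.
\end{thm}
\begin{proof}
We take $L=L_0$. Then $A=0$, $\Delta=2d$ and $C=1+\varepsilon$. In the $K3$ case $n=21$, and Proposition~\ref{prop:main} gives
\begin{align*}
2d\le\frac{49}{16}\Bigl(\frac{2\pi}{\log14}\Bigr)^{21}<2.5\cdot10^8.
\end{align*}
In the abelian case $n=5$, and we take $y=1/4$. We have $2^{r/2}/\pi>0.3\,r$ for every integer $r\ge1$. By Section~\ref{sec:local}, $w_b>0.3\,r_b$ whenever $r_b>0$. Since $\sum r_b\ge12$, Proposition~\ref{prop:global} gives $1.8<1+32/\sqrt{2d}$. Hence $2d<1600$.
\end{proof}

\subsection{The general case}
If $A$ contains short lattice vectors, the theta series in Proposition~\ref{prop:main} may be too large for it to be of use. We remove such vectors by passing to a reduction.

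\begin{thm}\label{thm:lattice}
For any fibration \eqref{fib}, we have $|\det M|<400\cdot16^{\,b_2(F)-2-\rho}$.
\end{thm}
\begin{proof}
Put $n_0=b_2(F)-\rho$ and start with $L=L_0$. Suppose that $L\cap A$ has a non-zero vector with $|v|^2\le16$. Its monodromy orbit spans a subspace of $A$, of dimension $j$ say. By Hadamard's inequality, the intersection of this subspace with $L$ has determinant at most $16^j$ in absolute value. We add the subspace to $A_1$. This lowers $n$ by $j$, and divides $\Delta$ by at most $16^j$. After finitely many steps we reach a reduction such that
\begin{align}\label{descent}
|\det M|\le16^{\,n_0-n}\Delta,
\end{align}
and such that $|v|^2>16$ for all non-zero $v\in L\cap A$.

Let $v\in L^\vee\cap A$ be non-zero. By Lemma~\ref{lem:basic}~(i), some $(\gamma-1)v$ is a non-zero vector of $L\cap A$. Its length is at most $2|v|$, so $|v|^2>4$.

We now estimate the two theta series for $y=y_n$, following Banaszczyk~\cite{Ban}. If $n=2$, then $A=0$ and both are equal to $1$. Let $n\ge3$. Since $\dim A\le n-2$, the second inequality of \eqref{gauss} gives
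\begin{align*}
\theta_{L\cap A}(y)-1\le e^{-8\pi y}\theta_{L\cap A}(y/2)
\le2^{(n-2)/2}\Bigl(\frac{11}{7(n+1)}\Bigr)^4\theta_{L\cap A}(y).
\end{align*}
The coefficient on the right is log-convex in $n$, and it is less than $1/29$ for $n=3$ and for $n=21$. Hence $\theta_{L\cap A}(y)<29/28$. Since $4/y\ge16y$, the same argument gives $\theta_{L^\vee\cap A}(1/y)<29/28$.

Proposition~\ref{prop:main} now implies $y^{-n/2}\Delta^{-1/2}>15/29>1/2$. Therefore $\Delta<4y^{-n}<4\cdot10^n$. By \eqref{descent} and $n\ge2$, we obtain
\begin{align*}
|\det M|<4\cdot10^n\cdot16^{\,n_0-n}\le400\cdot16^{\,n_0-2}.
\end{align*}
\end{proof}

\section{Projective models of $K3$ fibrations}\label{sec:models}
In this section $F$ is a $K3$ surface.

\subsection{A divisor of bounded fiber degree}
\begin{prop}\label{prop:divisor}
There is a divisor on $X$ whose restriction to the very general fiber is nef and big, with square $q<400\cdot16^{19}$.
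\end{prop}
\begin{proof}
We first find $\ell\in M$ with $0<(\ell,\ell)<400\cdot16^{19}$. For $\rho=1$ this is Theorem~\ref{thm:lattice}. For $\rho\ge2$ we have $4\rho\le16^{\rho-1}$, so it is enough to achieve $0<(\ell,\ell)\le4\rho|\det M|$.

Suppose that $M$ has a primitive isotropic vector $v$. There is $v'\in M$ with $0<(v,v')\le|\det M|$. Then $\ell=v'+jv$ has $0<(\ell,\ell)\le2|\det M|$ for a suitable integer $j$.

In the anisotropic case we use an argument which goes back to Blaney~\cite{Bla}. We claim that an anisotropic lattice of signature $(1,\rho-1)$ and absolute determinant $D$ represents a positive number at most $4\rho D^{1/\rho}$. This is clear for $\rho=1$. In general, Minkowski's theorem gives a primitive vector $v$ with $a=|(v,v)|\le\rho D^{1/\rho}$. We may assume that $(v,v)<0$. By induction, the projection of the lattice to $v^\perp$ has a vector of positive square $a'\le4\rho(D/a)^{1/(\rho-1)}$. A lift of it spans with $v$ an indefinite lattice of rank two and absolute determinant $aa'\le4\rho^2D^{2/\rho}$. By the reduction theory of binary forms, this lattice represents a positive number at most $2\sqrt{aa'}$. This proves the claim.

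Now $M$ is the Galois invariant part of the Picard group of the geometric generic fiber. After a change of sign, $\ell$ lies in the positive cone. Its orbit under the group generated by reflections in $(-2)$-classes contains a unique nef class~\cite[Chapter~8]{Huy}. The Galois group preserves this orbit and the nef cone, so the nef class is invariant. The Brauer group of $\CC(t)$ vanishes by Tsen's theorem. Hence the class comes from a divisor on the generic fiber, and we take its closure in $X$.
\end{proof}

\subsection{Multiplicities on a fiber}
Let $H$ be three times a divisor as in Proposition~\ref{prop:divisor}, and let $F$ be a very general fiber. We put $H_F=H|_F$ and $k=H_F^2=9q$. By Saint-Donat~\cite{SD}, the system $|H_F|$ is free and maps $F$ birationally onto a normal surface. It contracts exactly the $(-2)$-curves orthogonal to $H_F$.

\begin{lem}\label{lem:mult}
If $D\sim_\Q H_F$ is an effective $\Q$-divisor, then $\mult_xD\le61k$ for all $x\in F$.
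\end{lem}
\begin{proof}
If $x$ is not on a contracted curve, we intersect $D$ with a general member of $|H_F|$ through $x$. This gives $\mult_xD\le k$.

Otherwise $x$ lies over a rational double point, with exceptional curves $E_i$ and fundamental cycle $Z$. The maximal ideal of this point generates $\oO_F(-Z)$ by~\cite{Art}, so $H_F-Z$ is nef. Write $D=D'+\sum e_iE_i$, where $D'$ contains no $E_i$. Then
\begin{align*}
\sum_i D'\cdot E_i\le D'\cdot Z\le D'\cdot H_F=k.
\end{align*}
In particular $\mult_xD'\le k$. Since $D\cdot E_i=0$, the vector $(e_i)$ is the image of $(D'\cdot E_i)$ under the inverse Cartan matrix. The entries of this matrix are at most $30$ for every $ADE$ diagram of rank at most $19$. So $e_i\le30k$. At most two of the $E_i$ pass through $x$, and the lemma follows.
\end{proof}

\subsection{The degree of a birational model}
\begin{thm}\label{thm:model}
The threefold $X$ is birational to a hypersurface in $\PP^4$ of degree less than $3\cdot10^4q^2<10^{56}$. If the very general fiber has Picard number one, the degree can be taken less than $2\cdot10^{21}$.
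\end{thm}
\begin{proof}
The sheaf $\mathcal{E}=\pi_*\oO_X(H)$ is a sum of line bundles on $\PP^1$. After adding a multiple of $F$ to $H$, we may assume that the least degree of a summand is zero. Then the base locus of $|H|$ lies in finitely many fibers, and the map
\begin{align}\label{restr}
H^0(X,H-F)\to H^0(F,H_F)
\end{align}
is not surjective.

\begin{step}
The divisor $H-jF$ is not big for $j=122k+1$.
\end{step}
Suppose that $H-jF\sim_\Q B+D$, with $B$ ample and $D$ effective. Put $\lambda=2/j$, and take $F$ very general. Lemma~\ref{lem:mult} applies to the sum of $D|_F$ and an effective $\Q$-divisor equivalent to $B|_F$. It shows that $\mult_x(\lambda D)<1$ for every $x\in F$. So the multiplier ideal of $\lambda D$ is trivial near $F$ by~\cite[Proposition~9.5.13]{Laz}. For general $H'\in|H|$, the ideal
\begin{align*}
\jJ=\jJ\bigl(\lambda D+(1-\lambda)H'\bigr)
\end{align*}
is also trivial near $F$, by the Koll\'ar--Bertini theorem~\cite[Example~9.2.29]{Laz}. We have
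\begin{align*}
H-2F-K_X-\lambda D-(1-\lambda)H'\sim_\Q\lambda B.
\end{align*}
Nadel's vanishing theorem gives $H^1(X,\oO_X(H-2F)\otimes\jJ)=0$. By the exact sequence
\begin{align*}
0\to\oO_X(H-2F)\otimes\jJ\to\oO_X(H-F)\otimes\jJ\to\oO_F(H_F)\to0,
\end{align*}
the map \eqref{restr} is surjective. This is a contradiction.

\begin{step}
The volume of $H+F$.
\end{step}
We restrict to $F$ successively $m(j+1)$ times. Since $F$ has trivial normal bundle, we obtain
\begin{align*}
h^0(X,m(H+F))\le h^0(X,m(H-jF))+m(j+1)h^0(F,mH_F).
\end{align*}
Here $h^0(F,mH_F)=m^2k/2+2$. By Step~1 and $k=9q\ge18$, it follows that
\begin{align*}
\vol(H+F)\le3k(122k+2)<3\cdot10^4q^2.
\end{align*}

\begin{step}
The hypersurface.
\end{step}
All the summands of $\mathcal{E}(1)$ have positive degree. So $|H+F|$ separates general fibers and restricts to the complete system $|H_F|$ on each of them. It therefore defines a birational map, and the image has degree at most $\vol(H+F)$. A general projection of the image to $\PP^4$ is a birational hypersurface of the same degree. Finally we have $q<3.1\cdot10^{25}$ by Proposition~\ref{prop:divisor}. If the very general fiber has Picard number one, we can take $q<2.5\cdot10^8$ by Theorem~\ref{thm:rankone}.
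\end{proof}

\end{document}
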